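\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newenvironment{xpl}{\medskip\noindent{\bf Example.}}{\bigskip}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\bigskip}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\title{Yamabe Invariants and Definite Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth compact $4$-manifold with non-trivial definite
intersection form has Yamabe invariant smaller than that of the $4$-sphere
by at least a universal constant. This applies to every connected sum of
complex projective planes, whereas the estimate of Gursky and LeBrun covers
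sums of at most three. The proof uses a spin$^c$ harmonic spinor to select
a metric in each positive conformal class, and then uses Green's functions
to bound the volume of this metric from below.
\end{abstract}

\section{Introduction}

Let $M$ be a smooth compact connected $4$-manifold. For a Riemannian metric
$g$ with scalar curvature $s_g$ and volume measure $d\mu_g$, put
$$
{\cal S}(g)=\frac{\int_M s_g\,d\mu_g}{\left(\int_M d\mu_g\right)^{1/2}} .
$$
The {\em Yamabe constant} of a conformal class $\gamma$ is
$Y_\gamma=\inf_{g\in\gamma}{\cal S}(g)$, and the {\em Yamabe invariant}
\cite{okob,sch} of $M$ is $Y(M)=\sup_\gamma Y_\gamma$. It is positive exactly
when $M$ admits a metric of positive scalar curvature. Aubin \cite{aubin}
proved that
$$
Y(M)\leq Y(S^4)=8\sqrt6\,\pi\approx 61.56 ,
$$
and equality does not force $M$ to be a sphere: it also holds for
$S^1\times S^3$ \cite{okob,sch}.

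When $Y(M)$ is positive, it is hard even to decide whether Aubin's inequality
is strict. In dimension $3$ there are sharp results of Bray--Neves \cite{bn}
and Akutagawa--Neves \cite{an}, and a recent preprint of Loren \cite{loren}
treats all spherical space forms. In dimension $4$, LeBrun \cite{leb1} showed
that $Y(\CP_2)=12\sqrt2\,\pi\approx53.31$. Gursky and LeBrun \cite{gl} then
used spin$^c$ Dirac operators to prove that
\begin{equation}\label{old}
Y(M)\leq4\pi\sqrt{2b_2(M)+16}
\end{equation}
whenever $M$ has non-trivial definite intersection form. This is sharp for
$b_2=1$, but it improves on Aubin's bound only for $b_2\leq3$. We know of no
later estimate which goes beyond that range; see \cite{leb2,leb3} for recent
accounts of the subject. Our main result removes the restriction on $b_2$,
with a gap which does not depend on the manifold.

\begin{main}\label{A}
Let $M$ be a smooth compact connected oriented $4$-manifold with
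$b_2(M)\neq0$ and definite intersection form. Then
$$
Y(M)<Y(S^4)-\frac1{100}.
$$
\end{main}

In particular, Theorem B of \cite{gl} extends to any number of summands, and
infinitely many simply connected $4$-manifolds have $0<Y<Y(S^4)$:

\begin{main}\label{B}
For all $k\geq1$ and $m\geq0$,
$$
12\sqrt2\,\pi\leq Y\bigl(k\CP_2\#m(S^1\times S^3)\bigr)<8\sqrt6\,\pi-\frac1{100}.
$$
\end{main}

It was observed in \cite{gl} that blowing up a point lowers the Yamabe
invariant of a Hopf surface. We can now say more:

\begin{main}\label{C}
Every compact complex surface of class $VII$ with $b_2>0$ has
$Y<Y(S^4)-\frac1{100}$. In particular, blowing up a primary Hopf surface any
positive number of times strictly lowers its Yamabe invariant.
\end{main}

The gap is not confined to definite manifolds. The following complement to
Theorem \ref{A} needs only the estimates of \cite{gl}, applied to both
orientations.

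\begin{main}\label{D}
For $n\in\{2,3,4\}$,
$$
12\sqrt2\,\pi\leq Y(\CP_2\#n\overline{\CP}_2)\leq4\pi\sqrt{2n+15}<Y(S^4).
$$
\end{main}

The bound (\ref{old}) grows with $b_2$ because it contains the $L^2$ norm of
the curvature of a line bundle, which appears in the Weitzenb\"ock formula
for positive spinors. We use the same spin$^c$ structure as Gursky and
LeBrun, but apply the Weitzenb\"ock formula only to negative spinors, on which
self-dual curvature acts trivially. This yields an exact formula for the
amount by which a preferred metric falls short of Aubin's bound. A second
argument shows that the shortfall cannot be arbitrarily small.

Several ingredients have a history. The study of spinors on a scalar-flat
conformal blow-up goes back to Witten \cite{witten}; see also Ammann--Humbert
\cite{ah}. The conformal use of the twistor operator follows Hijazi
\cite{hijazi}. Writing a harmonic spinor as the derivative of a covariantly
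harmonic section is a device from instanton theory \cite{cg}.
Proposition \ref{green} below is a spinorial analogue of Colding's gradient
estimate for Green's functions \cite{colding}, and is closest to Manea's
version for closed manifolds \cite{manea}, which gives a proof of Bishop's
volume bound in dimension $4$. Those two results assume a lower bound on the
Ricci curvature, which is not available here.

We expect that the optimal bound in Theorem \ref{A} is $12\sqrt2\,\pi$, so
that $Y(k\CP_2)=Y(\CP_2)$ for every $k\geq1$. We do not prove this. Our
constant $1/100$ has not been optimized, and for $b_2\leq3$ the bound
(\ref{old}) remains the better one.

\section{Harmonic Spinors and Preferred Metrics}

Until Section \ref{last}, $M$ is a smooth compact connected oriented
$4$-manifold with $b_-=0$ and $b_2=k\geq1$, and $\gamma$ is a conformal class
with $Y_\gamma>0$. We write $\Delta=d^*d$ and $\Box=6\Delta+s$, identify
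vectors with $1$-forms, and normalize $2$-forms so that $|e^1\wedge e^2|=1$.
Hermitian products are linear in the first variable. Clifford multiplication
by a vector is skew-adjoint, with $X\cdot X\cdot=-|X|^2$.

Donaldson's theorem \cite{don} says that a definite intersection form of a
smooth compact oriented $4$-manifold is diagonalizable over $\mathbb Z$,
whatever the fundamental group. Hence there is an integral lift $\eta$ of
$w_2(M)$ which, modulo torsion, has coordinates $(3,1,\ldots,1)$ in an
orthonormal basis. Choose a spin$^c$ structure with $c_1(L)=\eta$ and spinor
bundles $V_\pm$, and give $L$ a unitary connection with $\gamma$-harmonic
curvature. Let $D$ be the Dirac operator on $V_+\oplus V_-$. Its restriction
to $V_+$ has index $(\eta^2-k)/8=1$.

Because $b_-=0$, the curvature of $L$ is self-dual, and so annihilates $V_-$.
For any metric in $\gamma$, the Weitzenb\"ock formula \cite{LM} therefore reads
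\begin{equation}\label{weitz}
D^2=\nabla^*\nabla+\frac s4\qquad\mbox{on }\Gamma(V_-).
\end{equation}
The twistor operator $T_X\phi=\nabla_X\phi+\frac14X\cdot D\phi$ satisfies
\begin{equation}\label{split}
|\nabla\phi|^2=|T\phi|^2+\tfrac14|D\phi|^2 .
\end{equation}
If $\tilde g=u^2g$, and the spinor bundles are identified isometrically in
the usual way, then we have the standard transformation laws
\begin{equation}\label{conf}
\tilde\Box f=u^{-3}\Box(uf),\quad
\tilde D(u^{-3/2}\phi)=u^{-5/2}D\phi,\quad
|\tilde T(u^{1/2}\phi)|_{\tilde g}^2=u^{-1}|T\phi|_g^2 .
\end{equation}

\begin{lem}\label{metric}
There are a metric $g\in\gamma$ and a section $\Psi$ of $V_+$ such that
$\Psi$ spans $\ker D$ and
$$
s=12|\Psi|^2,\qquad\int_Ms\,d\mu=32\pi^2 .
$$
\end{lem}
\begin{proof}
Choose $g_0\in\gamma$ with positive scalar curvature. By (\ref{weitz}), $D$
has no kernel on $V_-$. Since the index is $1$, its kernel is spanned by a
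single section $\Psi_0$ of $V_+$. The solution $u$ of
$\Box_{g_0}u=12|\Psi_0|^2$ is smooth, and is positive by the strong maximum
principle. By (\ref{conf}), $g=u^2g_0$ and $\Psi=u^{-3/2}\Psi_0$ have all the
required properties except the last. Multiplying $\Psi_0$ by $c>0$ multiplies
$\int s\,d\mu$ by $c^4$, so this too can be arranged.
\end{proof}

Fix $g$ and $\Psi$ from now on, and set
$$
\rho=|\Psi|^2,\qquad d\bar\mu=\frac3{8\pi^2}\,d\mu,\qquad
d\nu=\rho\,d\bar\mu,\qquad\epsilon=\bar\mu(M)-1 .
$$
Thus $\nu$ is a probability measure and $\Box=6(\Delta+2\rho)$. The symbol
$\|\cdot\|$ always denotes the $L^2$ norm for $\bar\mu$. Since
\begin{equation}\label{yam}
Y_\gamma\leq{\cal S}(g)=\frac{8\sqrt6\,\pi}{\sqrt{1+\epsilon}},
\end{equation}
our task is to bound $\epsilon$ from below.

A section $\phi$ of $V_-$ determines two real $1$-forms by
$$
\xi_\phi(X)+i\,\zeta_\phi(X)=\langle\phi,X\cdot\Psi\rangle .
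$$

\begin{lem}\label{alg}
There is a measurable self-dual $2$-form $\Omega$ with $|\Omega|\leq\sqrt2$
such that, for every Lipschitz section $\phi$ of $V_-$, the following hold
almost everywhere:
\begin{itemize}
\item[(a)] $|\xi_\phi|^2=\rho|\phi|^2$ and $\xi_\phi\cdot\phi=-|\phi|^2\Psi$;
\item[(b)] $\langle\alpha\wedge\zeta_\phi,\Omega\rangle=\langle\alpha,\xi_\phi\rangle$
for every real $1$-form $\alpha$;
\item[(c)] $\dv\xi_\phi=-\re\langle D\phi,\Psi\rangle$;
\item[(d)] $|(d\zeta_\phi)^-|\leq\sqrt{2\rho}\,|T\phi|$.
\end{itemize}
\end{lem}
\begin{proof}
Where $\rho=0$, put $\Omega=0$; then (a) and (b) are trivial. Where $\rho>0$,
the map $X\mapsto X\cdot\Psi$ is a real isomorphism $TM\to V_-$ which
multiplies lengths by $\sqrt\rho$, because $V_-$ has real rank $4$. Hence
$\xi_\phi\cdot\Psi=\rho\phi$, and (a) follows. The rule
$(JX)\cdot\Psi=iX\cdot\Psi$ defines an orthogonal almost-complex structure
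$J$ on this set, and $\zeta_\phi(X)=\xi_\phi(JX)$. Thus
$\Omega(X,Y)=\langle X,JY\rangle$ has norm $\sqrt2$ and satisfies (b). It is
self-dual, because
$\rho\langle\Omega,\alpha\rangle=-\re\langle\Psi,i\alpha\cdot\Psi\rangle$
vanishes for every anti-self-dual $2$-form $\alpha$.

Assertion (c) follows from $D\Psi=0$. For (d), let $\alpha$ be a real
anti-self-dual $2$-form, and let $e_j$ be an orthonormal frame. We have
$\alpha\cdot X-X\cdot\alpha=2\,\iota_X\alpha$ in the Clifford algebra, and
$\alpha$ annihilates $V_+$. Therefore
$$
\langle d(\xi_\phi+i\zeta_\phi),\alpha\rangle
=\frac12\sum_j\langle\nabla_j\phi,\alpha\cdot e_j\cdot\Psi\rangle
+\frac12\langle\phi,\alpha\cdot D\Psi\rangle .
$$
The last term is zero. Since $\sum_je_j\cdot\alpha\cdot e_j=0$ in dimension
$4$, we may replace $\nabla_j\phi$ by $T_j\phi$. Finally,
$|\alpha\cdot e_j\cdot\Psi|^2=2|\alpha|^2\rho$ for each $j$, so (d) follows
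from the Cauchy--Schwarz inequality.
\end{proof}

\section{Green's Functions}

Let $G_p(x)=G(p,x)$ be the Green's function of $\Delta+2\rho$ with respect to
$d\mu$. It is positive and symmetric, and $\int2\rho\,G_p\,d\mu=1$. Let
$Q=(D^2|_{V_-})^{-1}D$, which maps sections of $V_+$ to sections of $V_-$;
then $DQ$ is the identity on distributions orthogonal to $\Psi$. For $p\in M$,
define
\begin{equation}\label{def}
v_p=\frac{\rho(p)}{8\pi^2G_p},\qquad
\chi_p=\frac1{8\pi^2G_p^2}\,Q\bigl(2\rho(p)\,G_p\Psi-\Psi(p)\delta_p\bigr).
\end{equation}
The distribution in parentheses is orthogonal to $\Psi$. If $\rho(p)>0$, as
we assume for the rest of this section, then $v=v_p$ and $\chi=\chi_p$
therefore satisfy
\begin{equation}\label{pde}
(\Delta+2\rho)\frac1v=0,\qquad D(v^{-2}\chi)=\frac2v\,\Psi
\qquad\mbox{on }M-\{p\},
\end{equation}
and $\int(2/v)\,d\nu=3/\rho(p)$.

Let $r$ be the distance from $p$. The operators $(\Delta+2\rho)^{-1}$ and $Q$
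are classical pseudo-differential operators, and the leading singularities of
their kernels are the Euclidean ones, $1/(4\pi^2r^2)$ and
$-dr\cdot/(2\pi^2r^3)$. The term $Q(G_p\Psi)$ is $O(r^{-1})$. Hence, in a
radially parallel frame,
\begin{equation}\label{asym}
v=\tfrac12\rho(p)\,r^2+O(r^3),\qquad\chi=r\,dr\cdot\Psi(p)+O(r^2),
\end{equation}
and the remainders may be differentiated, losing one power of $r$. The same
kernel expansions show that $v_p(x)$ and $\chi_p(x)$ are smooth in $(p,x)$
off the diagonal, and are Lipschitz in $x$ uniformly in $p$. All integrations
by parts in this section are performed outside a small ball around $p$, and
(\ref{asym}) shows that the boundary terms tend to zero.

Now put
$$
\beta=\xi_\chi-dv,\qquad w=1-\frac{|\chi|^2}{2v}-\frac v2,\qquad
q=\frac{2\rho w}v+\frac{|\beta|^2}{v^2},\qquad\kappa(p)=\frac1{\rho(p)}-1 .
$$
By (\ref{asym}), $\beta=O(r^2)$, $w=O(r)$ and $dw=O(1)$.

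\begin{lem}\label{orth}
For every integer $j\geq-2$, we have
$\int v^j\langle dv,\beta\rangle\,d\bar\mu=0$. Moreover, $\|dv/v\|^2=2$.
\end{lem}
\begin{proof}
We have $v^{-2}\beta=\xi_{v^{-2}\chi}+d(1/v)$. By (\ref{pde}) and
Lemma \ref{alg}(c), its divergence is $-2\rho/v+2\rho/v=0$ on $M-\{p\}$.
Pairing it with $d(v^{j+3})$ proves the first claim. For the second, multiply
the first equation in (\ref{pde}) by $v$ and integrate.
\end{proof}

\begin{prop}\label{green}
If $\rho(p)>0$, then $w\geq0$, so that $q\geq0$ and $0\leq v\leq2$. Moreover,
\begin{equation}\label{exact}
\|T\chi/v\|^2+\|\beta/v\|^2=\int_Mq\,d\bar\mu=3\kappa(p).
\end{equation}
\end{prop}
\begin{proof}
By (\ref{pde}), the metric $\tilde g=v^{-2}g$ on $M-\{p\}$ is scalar-flat, and
$\tilde\Delta f=v^3(\Delta+2\rho)(f/v)$. In particular,
$\tilde\Delta v=2\rho v^3$. Set $\tilde\chi=v^{-1/2}\chi$. By (\ref{conf}) and
(\ref{pde}),
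$$
\tilde D\tilde\chi=2v^{3/2}\Psi,\qquad\tilde D(v^{3/2}\Psi)=0,\qquad
|\tilde T\tilde\chi|^2_{\tilde g}=v|T\chi|^2 .
$$
Thus $\tilde\nabla^*\tilde\nabla\tilde\chi=0$ by (\ref{weitz}), and
(\ref{split}) gives
$$
\tilde\Delta|\tilde\chi|^2=-2|\tilde\nabla\tilde\chi|^2_{\tilde g}
=-2v|T\chi|^2-2\rho v^3 .
$$
Since $w=1-\frac12(|\tilde\chi|^2+v)$, we conclude that
$\tilde\Delta w=v|T\chi|^2\geq0$. But $w\to0$ at $p$, so the minimum
principle shows that $w\geq0$. The definition of $w$ then gives $v\leq2$.

In terms of $g$, the equation for $w$ is
$(\Delta+2\rho)(w/v)=|T\chi|^2/v^2$. Integrating it, we obtain
$$
\int\frac{2w}v\,d\nu=\|T\chi/v\|^2 ,
$$
which is the first equality in (\ref{exact}). On the other hand, Lemmas
\ref{alg}(a) and \ref{orth} give
$$
\int\frac{2w}v\,d\nu=\int\frac2v\,d\nu-\|\xi_\chi/v\|^2-1
=\frac3{\rho(p)}-\bigl(2+\|\beta/v\|^2\bigr)-1 ,
$$
which is the second.
\end{proof}

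It follows that $\kappa\geq0$ wherever it is defined. Consequently
\begin{equation}\label{small}
0\leq\rho\leq1,\qquad\int(1-\rho)\,d\bar\mu=\epsilon\geq0,\qquad
\int\kappa\,d\nu\leq\epsilon .
\end{equation}
Together with (\ref{yam}), this already recovers Aubin's inequality for $M$.

\begin{xpl}
For the Fubini--Study class on $\CP_2$, the spinor $\Psi$ is parallel and $g$
is a Fubini--Study metric. One finds that $\rho=3/4$, $\epsilon=1/3$,
$\beta=0$ and $w=v/2$, where $v$ is the squared sine of the distance from
$p$, scaled so that the diameter is $\pi/2$. Thus (\ref{yam}) is an equality.
The optimal form of Theorem \ref{A} would follow if one could show that
$\epsilon\geq1/3$ always holds.
\end{xpl}

\section{Averaging over the Pole}

If $\epsilon$ is small, Proposition \ref{green} says that most of the
$\chi_p$ nearly solve the twistor equation. We will show that a certain
weighted average of them nearly solves it too. The corresponding $1$-forms
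$\zeta$ are then all nearly closed, and this will contradict
Lemma \ref{alg}(b). The first step is the following estimate.

\begin{lem}\label{closed}
For every Lipschitz section $\phi$ of $V_-$,
$$
\int_M|\langle d\zeta_\phi,\Omega\rangle|\,d\bar\mu
\leq2\sqrt{1+\epsilon}\,\|T\phi\|\leq\sqrt{3(1+\epsilon)}\,\|D\phi\| .
$$
\end{lem}
\begin{proof}
Stokes' theorem gives $\int d\zeta_\phi\wedge d\zeta_\phi=0$. By
Lemma \ref{alg}(d) and $\rho\leq1$, we thus have
$\|(d\zeta_\phi)^+\|=\|(d\zeta_\phi)^-\|\leq\sqrt2\,\|T\phi\|$. The first
inequality follows, since $\Omega$ is self-dual and
$\|\Omega\|^2\leq2(1+\epsilon)$. For the second, integrate (\ref{weitz}) and
use (\ref{split}) and $s\geq0$ to get $\|T\phi\|^2\leq\frac34\|D\phi\|^2$.
\end{proof}

For $\rho(p)>0$, set
$$
t_p=v_p-1\in[-1,1],\qquad I(p)=\int_M(5t_p^2-1)\,d\nu .
$$

\begin{lem}\label{moment}
If $\rho(p)>0$, then $D(t_p\chi_p)=(5t_p^2-1)\Psi+E_p$, where
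$$
\|E_p\|\leq\tfrac52\sqrt{3\kappa(p)} .
$$
Moreover, $I(p)^2\leq24\kappa(p)$ and $\|dv_p\|^2\geq\frac45-13\kappa(p)$.
\end{lem}
\begin{proof}
We omit the subscript $p$. The definition of $w$ can be written as
\begin{equation}\label{norm}
|\chi|^2+2vw=v(2-v)=1-t^2 ,
\end{equation}
and Lemma \ref{alg}(a) gives $dv\cdot\chi=-|\chi|^2\Psi-\beta\cdot\chi$. Since
$t\chi=(v^3-v^2)(v^{-2}\chi)$, it follows from (\ref{pde}) that
$$
D(t\chi)=2tv\,\Psi+\frac{3v-2}v\,dv\cdot\chi=(5t^2-1)\Psi+E,
$$
where
$$
E=(3v-2)\Bigl(2w\Psi-\frac{\beta\cdot\chi}v\Bigr).
$$
By the Cauchy--Schwarz inequality and (\ref{norm}),
$$
|E|\leq|3t+1|\sqrt{2vw+|\chi|^2}\,\sqrt q
=|3t+1|\sqrt{1-t^2}\,\sqrt q\leq\tfrac52\sqrt q ,
$$
where we used $|t|\sqrt{1-t^2}\leq\frac12$. The bound on $\|E\|$ now follows
from (\ref{exact}).

Next, $D(t\chi)$ is orthogonal to $\Psi$, and
$\re\langle\beta\cdot\chi,\Psi\rangle=-\langle\xi_\chi,\beta\rangle$. Using
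Lemma \ref{orth}, we find that
$$
I=-\int\re\langle E,\Psi\rangle\,d\bar\mu=-\int v(3v-2)\,q\,d\bar\mu .
$$
Since $-\frac13\leq v(3v-2)\leq8$ on $[0,2]$, this gives
$-24\kappa\leq I\leq\kappa$. We also have $-1\leq I\leq4$ by definition, so
$I^2\leq24\kappa$. Finally, Lemmas \ref{orth} and \ref{alg}(a), together with
(\ref{norm}), give
$$
\|dv\|^2=\|\xi_\chi\|^2-\|\beta\|^2
=\int(1-t^2)\,d\nu-\int v^2q\,d\bar\mu
\geq\frac45-\frac I5-12\kappa ,
$$
and $I\leq\kappa$ completes the proof.
\end{proof}

Now define a section of $V_-$ by
$$
\chi^*(x)=\int_Mt_p(x)\,\chi_p(x)\,d\nu(p).
$$
The points with $\rho(p)=0$ form a $\nu$-null set. By the uniform Lipschitz
bounds noted after (\ref{asym}), $\chi^*$ is Lipschitz, and it may be
differentiated under the integral sign.

\begin{lem}\label{avg}
$\|D\chi^*\|\leq20\sqrt\epsilon+20\epsilon$.
\end{lem}
\begin{proof}
By Lemma \ref{moment},
$$
D\chi^*=I^*\Psi+\int E_p\,d\nu(p),\qquad\mbox{where}\quad
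I^*(x)=\int\bigl(5t_p(x)^2-1\bigr)\,d\nu(p).
$$
By (\ref{small}), the second term has norm at most $\frac52\sqrt{3\epsilon}$.

To estimate the first, we exchange the roles of $p$ and $x$. Suppose that
$\rho(p)$ and $\rho(x)$ are positive. The symmetry of $G$ says that
$\rho(x)v_p(x)=\rho(p)v_x(p)$. If $\rho(p)\leq\rho(x)$, then
$$
|v_p(x)-v_x(p)|=v_x(p)\Bigl(1-\frac{\rho(p)}{\rho(x)}\Bigr)\leq2(1-\rho(p)),
$$
and the opposite case is symmetric. Since $|t|\leq1$, it follows that
$$
|5t_p(x)^2-5t_x(p)^2|\leq20(1-\rho(p))+20(1-\rho(x)).
$$
Integrating in $p$ gives $|I^*-I|\leq20\epsilon+20(1-\rho)$ wherever $\rho>0$.
Now $\int I^2d\nu\leq24\epsilon$ by Lemma \ref{moment}, and
$\int(1-\rho)^2d\nu\leq\epsilon/4$ because $\rho(1-\rho)\leq\frac14$. Hence
$$
\|I^*\Psi\|=\Bigl(\int(I^*)^2\,d\nu\Bigr)^{1/2}
\leq\sqrt{24\epsilon}+20\epsilon+10\sqrt\epsilon .
$$
The lemma follows, since $\sqrt{24}+10+\frac52\sqrt3<20$.
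\end{proof}

\begin{prop}\label{gap}
$\epsilon>1/3000$.
\end{prop}
\begin{proof}
Write $\zeta_p=\zeta_{\chi_p}$. Since $\zeta_{\chi^*}=\int t_p\zeta_p\,d\nu(p)$,
we have
$$
\int dv_p\wedge\zeta_p\,d\nu(p)=d\zeta_{\chi^*}-\int t_p\,d\zeta_p\,d\nu(p).
$$
Take the inner product with $\Omega$ and integrate against $\bar\mu$. By
Lemmas \ref{alg}(b), \ref{orth} and \ref{moment}, the left-hand side becomes
$$
\int\|dv_p\|^2\,d\nu(p)\geq\frac45-13\epsilon .
$$
On the right, we apply Lemma \ref{closed} to $\chi^*$ and to each $\chi_p$.
Here $|t_p|\leq1$, and $\|T\chi_p\|\leq2\sqrt{3\kappa(p)}$ by
Proposition \ref{green}. Using Lemma \ref{avg} and
$\int\sqrt\kappa\,d\nu\leq\sqrt\epsilon$, we obtain
$$
\frac45-13\epsilon\leq\sqrt{3(1+\epsilon)}\,\bigl(\|D\chi^*\|+4\sqrt\epsilon\bigr)
\leq\sqrt{3(1+\epsilon)}\,\bigl(24\sqrt\epsilon+20\epsilon\bigr).
$$
If $0\leq\epsilon\leq1/3000$, the left-hand side exceeds $0.79$, while the
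right-hand side is less than $0.78$.
\end{proof}

\section{The Main Theorems}\label{last}

\begin{thm}\label{final}
Let $M$ be a smooth compact connected oriented $4$-manifold with non-trivial
definite intersection form. Then
$$
Y(M)\leq\sqrt{\frac{3000}{3001}}\;Y(S^4).
$$
\end{thm}
\begin{proof}
The Yamabe invariant does not depend on the orientation, so we may assume
that $b_-=0$. If $Y_\gamma>0$, then (\ref{yam}) and Proposition \ref{gap}
show that $Y_\gamma$ satisfies the stated bound. If $Y_\gamma\leq0$, it does
so trivially. Now take the supremum over $\gamma$.
\end{proof}

Since $8\sqrt6\,\pi\,(1-\sqrt{3000/3001})>0.0102$, this proves
Theorem \ref{A}, and with it the upper bound in Theorem \ref{B}. The lower
bounds in Theorems \ref{B} and \ref{D} are known \cite{gl,leb3}. They follow
from the values of $Y(\CP_2)$ and $Y(S^1\times S^3)$ and from Kobayashi's
inequality \cite{okob}, which says that
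$Y(M_1\#M_2)\geq\min\{Y(M_1),Y(M_2)\}$ if both invariants are non-negative.

A surface of class $VII$ has $b_1=1$ and $p_g=0$, and a surface with odd
$b_1$ has $b_+=2p_g$ \cite{bpv}. Its intersection form is therefore negative
definite, so Theorem \ref{A} applies if $b_2>0$. A primary Hopf surface is
diffeomorphic to $S^1\times S^3$, and so has $Y=Y(S^4)$, while its blow-ups
are of class $VII$ with $b_2>0$. This proves Theorem \ref{C}.

It remains to prove the upper bound in Theorem \ref{D}. We use the following
result of Gursky and LeBrun \cite{gl}, valid on any smooth compact oriented
$4$-manifold $M$. If $\eta$ is a non-torsion integral lift of $w_2$ such that
$\eta^2$ exceeds the signature $\tau(M)$, then every conformal class satisfies
\begin{equation}\label{GL}
Y_\gamma\leq4\pi\sqrt{2(\eta^+)^2},
\end{equation}
where $\eta^+$ is the $\gamma$-self-dual part of $\eta$.

\begin{prop}
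If $M=\CP_2\#n\overline{\CP}_2$, where $2\leq n\leq4$, then
$Y_\gamma\leq4\pi\sqrt{2n+15}$ for every conformal class $\gamma$.
\end{prop}
\begin{proof}
Let $\omega$ be the class of a non-zero self-dual harmonic form. Consider the
orthogonal bases $h,e_1,\ldots,e_n$ of $H^2(M,\mathbb Z)$ with $h^2=1$,
$e_j^2=-1$ and $h\cdot\omega>0$. Choose one which minimizes $h\cdot\omega$.
This is possible because $\omega^2>0$, so that only finitely many such $h$
have $h\cdot\omega$ below a given bound. After rescaling $\omega$, and
changing the signs and order of the $e_j$, we may assume that $h\cdot\omega=1$
and that the numbers $a_j=e_j\cdot\omega$ satisfy
$a_1\geq\cdots\geq a_n\geq0$. Put $a_j=0$ for $j>n$. Then
$\omega^2=1-\sum a_j^2$, and $(\eta^+)^2=(\eta\cdot\omega)^2/\omega^2$ for
every $\eta$.

Let $c=h-e_1-e_2$ if $n=2$, and $c=h-e_1-e_2-e_3$ otherwise. Reflection in
$c$ preserves the lattice and each component of the positive cone, and adds a
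positive multiple of $c$ to $h$. Minimality thus gives $c\cdot\omega\geq0$;
that is, $a_1+a_2+a_3\leq1$.

Suppose first that $a_1\leq\frac12$. Then $S=\sum a_j\leq\frac43$ and
$\omega^2\geq1-S/2$, so
$$
9\omega^2-(3-S)^2\geq S\bigl(\tfrac32-S\bigr)\geq0 .
$$
The class $\eta=3h-\sum e_j$ has $\eta^2=9-n>\tau(M)$ and
$\eta\cdot\omega=3-S$. Hence (\ref{GL}) gives $Y_\gamma\leq4\pi\sqrt{18}$.

Now suppose that $a_1>\frac12$, and put $f=1-a_1\in(0,\frac12)$. Then
$a_2^2+a_3^2+a_4^2\leq(a_2+a_3)^2\leq f^2$, so
$\omega^2\geq1-a_1^2-f^2=2a_1f\geq f$. The classes $h-e_1-3e_2$ and
$3(h-e_1-e_2)$ both have square $-9$, and their products with $\omega$ are
$f-3a_2$ and $3(f-a_2)$. Since $0\leq a_2\leq f$, one of these numbers lies in
$[-f,f]$. Add $\pm e_3,\ldots,\pm e_n$ in turn to the corresponding class,
choosing each sign so that the product with $\omega$ stays in $[-f,f]$; this
can be done because $a_j\leq f$. The resulting class $\eta$ has odd
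coordinates, $\eta^2=-(n+7)$, and $|\eta\cdot\omega|\leq f$.

For the reversed orientation, the signature is $n-1$, the square of $\eta$ is
$n+7$, and the self-dual part of $\eta$ has square
$$
n+7+\frac{(\eta\cdot\omega)^2}{\omega^2}\leq n+7+f\leq n+\frac{15}2 .
$$
The claim now follows from (\ref{GL}).
\end{proof}

Since $Y(S^4)=4\pi\sqrt{24}$, this completes the proof of Theorem \ref{D}.

\end{document}
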